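\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Norm}{Norm}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fP}{\mathfrak P}

\begin{document}

\title[Sums of two seventh powers]{The equation $x^7+y^7=z^p$ for a positive proportion of prime exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the generalized Fermat equation of signature $(7,7,p)$ has only trivial primitive solutions for a set of primes $p$ of density $5/12$. The proof combines the modular approach, cyclotomic descent and a Golod--Shafarevich construction with a new height bound, of Thue--Siegel type, for points that lift to large abelian covers of curves.
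\end{abstract}

\maketitle

\section{Introduction}

An integer solution of the generalized Fermat equation $x^q+y^r=z^p$ is \emph{primitive} if $\gcd(x,y,z)=1$ and \emph{non-trivial} if $xyz\neq0$. For fixed exponents with $1/p+1/q+1/r<1$ there are finitely many primitive solutions \cite{DG}, and all of them are expected to be trivial once $p,q,r\geq3$. This paper concerns the family
\begin{equation}\label{eqn:main}
x^7+y^7=z^p,\qquad p\text{ prime}.
\end{equation}
The exponent $p=7$ goes back to Lam\'e, and $p=2,3$ are due to Darmon and Merel \cite{DM}. Dahmen and Siksek \cite{DS} treated $p=5$, and $p=11$ under GRH, by computing Mordell--Weil ranks of Jacobians of dimension $(p-1)/2$.

The obstacle to treating infinitely many $p$ is the solution $(1,0,1)$. It survives every local test, and the known Frey elliptic curves do not have complex multiplication there. Following Darmon's program \cite{Da}, Billerey, Chen, Dieulefait and Freitas \cite{BCDF1,BCDF2} excluded solutions with $2\nmid xy$ or $7\mid x+y$. They reduced the rest, for large $p$, to the Cartan case of Darmon's big image conjecture, which is open. Asymptotic results are also known when a coefficient is inserted that removes this solution; see \cite{Fr}. We know of no earlier result that solves \eqref{eqn:main} itself for infinitely many primes.

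\begin{thm}\label{thm:main}
For all but $O(X\log\log X/(\log X)^2)$ of the primes $p\leq X$ with
\[
p\equiv2\pmod 3,\qquad p\not\equiv1\pmod 7,
\]
equation \eqref{eqn:main} has no non-trivial primitive solutions. In particular this holds for a set of primes of density $5/12$.
\end{thm}

Let $\zeta$ be a primitive seventh root of unity. For $p<100$ and $7\nmid z$, the first step in \cite{DS} shows that $x+\zeta y$ is a $p$-th power in $\Z[\zeta]$, and the second step is Chabauty's method. The following theorem replaces the second step.

\begin{thm}\label{thm:power}
For all but $O(X\log\log X/(\log X)^2)$ of the primes $p\leq X$ with $p\not\equiv1\pmod7$, equation \eqref{eqn:main} has no non-trivial primitive solution for which $x+\zeta y$ is a $p$-th power in $\Z[\zeta]$.
\end{thm}

Its proof uses no information about Mordell--Weil groups. It rests on the following bound, in which $h$ is the absolute logarithmic height.

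\begin{thm}\label{thm:height}
Let $Y$ be a smooth projective geometrically connected curve over a number field $L$. Let $\tau:Y\to\PP^1$ be a cover over $L$ whose geometric monodromy group is a $p$-group, unramified outside a set $B\subseteq\mu_b$, where $b\geq2$. Let $W$ be an abelian group of $L$-automorphisms of the cover, and write $n=\#W$ and $\deg\tau=mn$. Let $Q,R\in Y(L)$ lie above distinct points $\alpha,\rho\notin B\cup\{\infty\}$, with $\rho\in\mu_b\cup\{0\}$. Suppose that $|\alpha-\rho|_v<1$ for at most $s$ places $v$ of $L$, where $s\geq1$. If $n\geq16s$, then
\[
h(\alpha)^2\leq C\,b^3m^5\bigl(h(\alpha)+s+(m-1)n\bigr)\log^2(bmn),
\]
with an absolute constant $C$.
\end{thm}

The hypothesis $n\geq16s$ is of the kind met in Runge's method \cite{Bo1}. The point is the square on the left. One may always take $s\ll[L:\Q](h(\alpha)+1)$, so the theorem applies to rational points, with no integrality assumption. Each large abelian cover to which $\alpha$ and $\rho$ both lift then excludes an interval of values of $h(\alpha)$. For \eqref{eqn:main} we construct covers whose intervals overlap and exhaust all possible heights. The first are Kummer covers, the next come from Kummer's descent for Fermat's equation, and the last lie in an infinite pro-$p$ tower.

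The proof of Theorem~\ref{thm:height} draws on Bombieri's equivariant Thue--Siegel principle \cite{Bo2} and on Vojta's divisors \cite{Vo}. The tower exists because the Galois group grows more slowly than the geometric fundamental group. A comparison of this kind underlies Kim's method \cite{Ki}, and Golod--Shafarevich towers of curves with a split point were built by Keller and Pagano \cite{KP}. The passage from Theorem~\ref{thm:power} to Theorem~\ref{thm:main} is the method of Kraus \cite{Kr}, averaged over $p$ in the manner of \cite{AH}. This passage, and nothing else, uses the recent preprint \cite{TP} on primes in progressions.

\section{Preliminaries}

\subsection{Notation}

Let $K=\Q(\zeta)$ and $\OO=\Z[\zeta]$, and let $\sigma_c$ be the automorphism $\zeta\mapsto\zeta^c$. Let $\xi$ be a primitive $p$-th root of unity, $F=K(\xi)$ and $\Delta=\Gal(F/K)$, and let $\omega:\Delta\to\F_p^*$ be the cyclotomic character. Outside Section~\ref{sec:height} the prime $p$ is assumed to be large. Implied constants are absolute unless we say otherwise.

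For a non-trivial primitive solution of \eqref{eqn:main} we write
\[
\ell_a=x+\zeta^ay,\qquad t=y/x,\qquad H=h(t)=\log\max(|x|,|y|).
\]
Since $|z|\geq2$ we have $H\gg p$.

\subsection{The modular approach}

Let $J(x,y)$ be the Jacobian of Kraus' curve
\[
Y^2=X^7+7xyX^5+14x^2y^2X^3+7x^3y^3X+y^7-x^7.
\]
It has real multiplication by $K^+=\Q(\zeta+\zeta^{-1})$, and purely toric reduction at the primes $q\nmid14$ dividing $z$ \cite{BCDF1}. By \cite[Theorem 1.4]{BCDF2}, a non-trivial primitive solution has $2\mid xy$ and $7\nmid x+y$, and for every prime $\mathfrak p\mid p$ of $K^+$ we have
\begin{equation}\label{eqn:iso}
\overline\rho_{J(x,y),\mathfrak p}\simeq\overline\rho_{J(0,1),\mathfrak p}\otimes\chi,\qquad\chi^2=1.
\end{equation}
In particular $\gcd(z,14)=1$. So the $\ell_a$ are pairwise coprime, and as $\OO$ is a principal ideal domain,
\begin{equation}\label{eqn:factor}
x+y=z_1^p,\qquad x+\zeta y=\varepsilon\beta^p\qquad(z_1\in\Z,\ \varepsilon\in\OO^*,\ \beta\in\OO).
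\end{equation}

The Jacobian $J(0,1)$ of $Y^2=X^7+1$ has complex multiplication by $K$. Let $\psi$ be its Hecke character. Replacing $\psi$ by a conjugate, we have for $\gamma\in\OO$ prime to $14$
\begin{equation}\label{eqn:psi}
\psi(\gamma\OO)=\pm\zeta^j\sigma_1(\gamma)\sigma_2(\gamma)\sigma_3(\gamma),\qquad j=j(\gamma).
\end{equation}

\begin{lem}\label{lem:CM}
Let $\fq\nmid p$ be a prime of $K$ dividing $z$. For every prime $\fP\mid p$ of $K$, the number $\psi(\fq)$ is congruent to $\pm1$ or $\pm\Norm\fq$ modulo $\fP$.
\end{lem}

\begin{proof}
Compare the eigenvalues of Frobenius at $\fq$ on the two sides of \eqref{eqn:iso}, using the toric reduction of $J(x,y)$.
\end{proof}

\subsection{Good primes}

For $k\geq2$ let $\mathcal B_k$ be the product of the generalized Bernoulli numbers $B_{k,\chi}$, taken over the three characters $\chi$ of conductor dividing $7$ with $\chi(-1)=(-1)^k$. It is a non-zero rational number. We call $p$ \emph{good} if
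\begin{enumerate}
\item[(G1)] $p-1$ has a divisor $M$ with $(\log p)^3\leq M\leq p^{1/4}$;
\item[(G2)] $p$ does not divide the numerator of $\mathcal B_k$ for $2\leq k\leq p^{1/3}$;
\item[(G3)] $p\nmid\#K_{2j-2}(\OO[1/7])$ for $2\leq j\leq10\log\log p$.
\end{enumerate}

\begin{lem}\label{lem:good}
All but $O(X\log\log X/(\log X)^2)$ primes $p\leq X$ are good.
\end{lem}

\begin{proof}
The upper bound sieve gives this estimate for the number of $p\leq X$ such that $p-1$ has no prime factor in $[(\log X)^3,X^{1/8}]$. This deals with (G1). The numerator of $\mathcal B_k$ is at most $\exp(O(k\log k))$, so (G2) fails $O(X^{2/3}\log X)$ times. The order in (G3) divides $(7^{j-1}-1)\#K_{2j-2}(\OO)$. By Soul\'e's bound for torsion in $K$-theory (\cite{So}, sharpened in \cite[Theorem 1.1]{BEH}), this number has at most $\exp(j^{O(1)})$ prime factors. So (G3) fails $X^{o(1)}$ times.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

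By \eqref{eqn:factor}, Theorem~\ref{thm:main} follows from Theorem~\ref{thm:power} and the next proposition.

\begin{prop}\label{prop:unit}
For all but $O(X/(\log X)^3)$ of the primes $p\leq X$ with $p\equiv2\pmod3$, the unit $\varepsilon$ in \eqref{eqn:factor} is a $p$-th power for every non-trivial primitive solution.
\end{prop}

We use the following consequence of \cite[Corollary 37]{TP}. There is a constant $C_0$ such that, for all but $O(X/(\log X)^3)$ integers $n\leq X$, some prime $q\equiv1\pmod n$ satisfies $q\leq n(\log n)^{C_0}$.

\subsection{Torsion points on a cubic}

Put $A=\ell_1\ell_2\ell_4/\ell_0^3\in\Q(\sqrt{-7})$. The norm of $\varepsilon$ to this field is $\pm1$, so $A$ is a $p$-th power. Expanding gives
\begin{equation}\label{eqn:A}
A+\overline A=2-\frac{7xy}{(x+y)^2},\qquad (A-\overline A)^2=-\frac{7x^2y^2(x-y)^2}{(x+y)^6}.
\end{equation}
Hence $\Theta(A,\overline A)=0$, where
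\[
\Theta(a,a')=4D^3+7D^2+49(a-a')^2,\qquad D=a+a'-2.
\]

\begin{lem}\label{lem:torsion}
The only zero of $\Theta$ in roots of unity is $(1,1)$.
\end{lem}

\begin{proof}
At such a zero, $D^3$ is divisible by $49$ at every prime above $7$. Suppose $D\neq0$. Then the mean of $|D|^2$ over the conjugates is at least $7^{4/3}>13$. Now $|D|^2\leq2|a-1|^2+2|a'-1|^2$. The mean of $|a-1|^2$ is $4$ if $a=-1$, is $3$ if $a$ has order $3$, and is at most $5/2$ otherwise. So one of $a,a'$ is $-1$ and the other has order $2$ or $3$. Then $|D|^2=16$ or $13$, which is prime to $7$. Therefore $D=0$, and $a=a'=1$.
\end{proof}

\subsection{Auxiliary primes}

\begin{proof}[Proof of Proposition~\ref{prop:unit}]
Let $\theta=\zeta+\zeta^{-1}$. By Lemma~\ref{lem:torsion},
\[
R_k=\Norm(\theta^k-1)\prod_{(a,a')\in\mu_k^2\setminus\{(1,1)\}}\Theta(a,a')
\]
is a non-zero integer. It has $O(k^2)$ prime factors. So only $O(X^{3/4})$ primes $p$ satisfy $kp+1\mid R_k$ for some $k\leq X^{1/4}$. By the quoted result with $n=7p$, we may therefore assume that there is a prime
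\[
q=kp+1\equiv1\pmod7,\qquad k\leq p^{1/4},\qquad q\nmid R_k.
\]
Let $\fq$ be a prime of $K$ above $q$.

Suppose that $q\mid z$. Lemma~\ref{lem:CM} gives $\psi(\fq)^2=1+p\gamma$ with $\gamma\in\OO$. All conjugates of $\psi(\fq)^2$ have absolute value $q$. So those of $\gamma$ have absolute value at most $k+1$, and
\[
p(\gamma\overline\gamma-k^2)=2k-\gamma-\overline\gamma.
\]
Every conjugate of the right side is smaller than $p$ in absolute value, so both sides vanish. Then $\gamma=k$ and $\psi(\fq)^2=q$, which contradicts \eqref{eqn:psi}.

Thus $q\nmid z$, and $A$ and $\overline A$ reduce to $k$-th roots of unity modulo $\fq$. As $q\nmid R_k$, both reduce to $1$, and \eqref{eqn:A} gives $q\mid xy$. Hence $\ell_1/\ell_0\equiv1$ or $\zeta$ modulo $q$, and $\varepsilon$ lies in the kernel of
\[
\OO^*/(\OO^*)^p\longrightarrow(\OO/q)^*/((\OO/q)^*)^p.
\]
This kernel is Galois stable, and it does not contain $\theta$ because $q\nmid R_k$. The source has dimension $2$, and $\sigma_2^2+\sigma_2+1$ annihilates it. For $p\equiv2\pmod3$ it is therefore irreducible, and the kernel is trivial.
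\end{proof}

\section{Proof of Theorem~\ref{thm:power}}

Throughout this section $p\not\equiv1\pmod7$ is a large good prime, and $(x,y,z)$ is a non-trivial primitive solution for which $\ell_1$ is a $p$-th power. Then every $\ell_a$ is a $p$-th power in $\OO$. We deduce three statements from Theorem~\ref{thm:height}.

\begin{prop}\label{prop:first}
We have $H\gg p^5$.
\end{prop}

\begin{prop}\label{prop:second}
We have $\log H>(\log p)^{20}$.
\end{prop}

\begin{prop}\label{prop:third}
We have $\log H\leq(\log p)^{20}$.
\end{prop}

The last two are incompatible, so with Lemma~\ref{lem:good} they prove Theorem~\ref{thm:power}.

\subsection{Kummer covers}

\begin{proof}[Proof of Proposition~\ref{prop:first}]
We apply Theorem~\ref{thm:height} twice, with $L=F$, $\alpha=t$, $b=14$ and $m=1$.

First adjoin to $F(T)$ the $p$-th roots of $(1+\zeta^aT)/(1+\zeta^{-a}T)$ for $a=1,2,3$, and take $\rho=-1$. These functions take $p$-th power values at $t$ and at $-1$, and $n=p^3$. As $t+1=z_1^p/x$, we may take $s\ll p+H\ll H$. If $n\geq16s$ we obtain $H\ll\log^2p$, which is false. Hence $H\gg p^3$.

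Next adjoin the $p$-th roots of
\begin{equation}\label{eqn:kummer}
(1+\zeta^aT)/(1+T),\qquad a=1,\dots,6,
\end{equation}
and take $\rho=0$. Now $n=p^6$ and $s\ll pH$. If $n\geq16s$ we obtain $H\ll p\log^2p$, which we have just excluded. Hence $H\gg p^5$.
\end{proof}

\subsection{A second descent}

\begin{lem}\label{lem:local}
The prime $p$ divides $xy(x^2-y^2)$.
\end{lem}

\begin{proof}
Since $p\not\equiv1\pmod7$, the numbers $\ell_1,\dots,\ell_6$ are prime to $p$. By Lemma~\ref{lem:CM} and \eqref{eqn:psi}, some $\pi=\zeta^j\ell_1\ell_2\ell_3$ is fixed modulo $p$ by $\sigma_p$. It is then fixed by $\sigma_2$ or by $\sigma_{-1}$.

In the first case let $\gamma=\ell_1\ell_3$. In the second case let $\gamma=\ell_2^2$, and note that $\pi\sigma_2(\pi)=\zeta^{3j}\ell_2^2\,(\ell_1\ell_6)(\ell_3\ell_4)$ is also fixed by $\sigma_{-1}$. In both cases $\gamma\equiv\zeta^e\overline\gamma\pmod p$ for some $e$. Write $\gamma=\sum_{i\in\Z/7}c_i\zeta^i$ in the form
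\[
x^2+xy\zeta+xy\zeta^3+y^2\zeta^4\qquad\text{or}\qquad x^2+2xy\zeta^2+y^2\zeta^4.
\]
Then $c_i-c_{e-i}$ modulo $p$ does not depend on $i$, and it vanishes when $2i=e$. If $p\nmid xy$, the support of $(c_i)$ is stable under $i\mapsto e-i$ only for $e=4$. This gives $x^2\equiv y^2$.
\end{proof}

Choose $w\in\OO$ with $w^p=\zeta^3\ell_1$, and put $u=w/\overline w$. Then
\begin{equation}\label{eqn:fermat}
w^p+\overline w^{\,p}=(\zeta^3+\zeta^4)z_1^p,\qquad u^p=\frac{1+\zeta t}{\zeta+t},\qquad h(u)=\frac{H+O(1)}p.
\end{equation}
By Lemma~\ref{lem:local} there is $\rho\in\mu_{14}$ with $u\equiv\rho\pmod p$. If $\rho=-1$, then $p\mid z_1$ and $u\equiv-1\pmod{p^{p-1}}$. In all cases
\begin{equation}\label{eqn:close}
\frac{1+\xi^lu}{1+\xi^l\rho}\equiv1\pmod p\qquad(l\in\F_p^*).
\end{equation}
For $2\leq k\leq p-2$ choose integers $n_l\equiv l^{-k}\pmod p$ with sum zero, and define
\[
f_k(T)=\prod_{l\in\F_p^*}\left(\frac{1+\xi^lT}{1+\xi^l\rho}\right)^{n_l}.
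\]
The group $\Delta$ acts by $\omega^k$ on the class of $f_k$ modulo $p$-th powers.

\begin{lem}\label{lem:split}
If $2\leq k\leq p^{1/3}$, then $f_k(u)$ is a $p$-th power in $F$.
\end{lem}

\begin{proof}
The factors $\overline w+\xi^lw$ of $w^p+\overline w^{\,p}$ are pairwise coprime away from $p$. So by \eqref{eqn:fermat} the valuations of $f_k(u)$ away from $p$ are multiples of $p$. In a completion of $F$ above $p$, let $U^{(i)}$ denote the higher unit groups. We have $f_k(u)\in U^{(p-1)}$ by \eqref{eqn:close}. The group $U^{(p+1)}$ consists of $p$-th powers, and $\Delta$ acts on $U^{(p-1)}/U^{(p+1)}$ through the characters $1$ and $\omega$ only. Hence $f_k(u)$ is a local $p$-th power, and $F(f_k(u)^{1/p})/F$ is unramified.

Since $u\overline u=1$ and $\sum n_l=0$, the number $f_k(u)$ is real. Suppose that it is not a $p$-th power. By Kummer duality, the $p$-part of the class group of $F$ then has a non-zero eigenspace for an odd character $\chi^{-1}\omega^{1-k}$, where $\chi$ has conductor dividing $7$. Thus $\chi(-1)=(-1)^k$. By Stickelberger's theorem and Kummer's congruence \cite[Chapters 5 and 6]{Wa},
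\[
B_{k,\chi}/k\equiv B_{1,\chi\omega^{k-1}}\equiv0
\]
modulo a prime above $p$. The other factors of $\mathcal B_k$ are $p$-integral, so this contradicts (G2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:second}]
Suppose that $\log H\leq(\log p)^{20}$. Take $M$ as in (G1), let $r=\lfloor\log H/\log p\rfloor+2$, and adjoin to $F(T)$ the $p$-th roots of $f_{1+iM}$ for $1\leq i\leq r$. The exponent vectors of these functions are independent modulo $p$. So we get a geometrically connected cover with group $W\simeq\F_p^r$, branched only at the points $-\xi^l$ with $l\neq0$. It splits completely above $\rho$, and also above $u$ by Lemma~\ref{lem:split}.

Let $L$ be the fixed field of the subgroup $\Delta_M\subseteq\Delta$ of order $M$. As $\omega^{1+iM}=\omega$ on $\Delta_M$, the function field of our cover is abelian over $L(T)$, with group $W\times\Delta_M$. So the cover descends to a Galois cover over $L$ with group $W$. It still splits above $\rho$ and $u$, because $p\nmid M$.

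Apply Theorem~\ref{thm:height} with $\alpha=u$, $b=14p$, $m=1$ and $s\ll[L:\Q]h(u)\ll H/M$. We have $n=p^r\geq pH\geq16s$, and so
\[
\frac{H^2}{p^2}\ll p^3\,\frac HM\log^2H,\qquad\text{whence}\qquad\frac H{\log^2H}\ll\frac{p^5}{\log^3p}.
\]
This contradicts Proposition~\ref{prop:first}.
\end{proof}

\subsection{An infinite tower}

Let $\Omega$ be the maximal pro-$p$ extension of $\overline\Q(T)$ that is unramified outside $-\mu_7$ and has all ramification indices dividing $p$. Its Galois group is the pro-$p$ group
\[
\Pi=\langle g_1,\dots,g_6\mid g_1^p,\dots,g_6^p,(g_1\cdots g_6)^p\rangle.
\]
Let $\Lambda=\F_p[[\Pi]]$, let $I$ be its augmentation ideal, and put $\Pi_j=\Pi\cap(1+I^j)$. Places of $\Omega$ above $0$ and $t$ define sections $s_0,s_t:G_K\to\Gal(\Omega/K(T))$. For $\sigma\in G_K$ and $g\in\Pi$ put
\[
\sigma(g)=s_0(\sigma)gs_0(\sigma)^{-1},\qquad c(\sigma)=s_t(\sigma)s_0(\sigma)^{-1}.
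\]
Then $c$ is a cocycle with values in $\Pi$. The quotient $\Pi/\Pi_2\simeq\mu_p^6$ corresponds to the cover \eqref{eqn:kummer}. Hence $G_K$ acts on $I^j/I^{j+1}$ by $\omega^j$, and $c(G_F)\subseteq\Pi_2$.

Inertia groups at primes not dividing $7p$ act trivially on $\Pi$, and $c$ is trivial on them. Indeed, at such a prime the points of $-\mu_7\cup\{0\}$ remain distinct, and $t$ meets $-\mu_7$ with multiplicity divisible by $p$. The assertion is then the usual consequence of Grothendieck's specialization theorem and Abhyankar's lemma; compare \cite{Be} and \cite[Section 3]{DG}.

Call an open subgroup $U\subseteq\Pi$ \emph{admissible} if it is $G_F$-stable and contains $c(G_F)$. The fixed field of $Us_0(G_F)$ then defines a geometrically connected curve $Y_U/F$ with rational points above $0$ and $t$. Let $V(U)=U/U^p[U,U]$, and let $W(U)$ be the quotient of the coinvariants $V(U)_{G_F}$ by the image of $c(G_F)$. If $W$ is a quotient of $W(U)$, then $U'=\ker(U\to W)$ is admissible, and $Y_{U'}\to Y_U$ is Galois over $F$ with group $W$.

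\begin{lem}\label{lem:tower}
For every integer $\nu\geq6(\log p)^{18}$ there is an admissible $U$ with $[\Pi:U]\leq p^{2\nu}$ and $\dim W(U)\geq p\nu$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:third}]
Suppose that $\log H>(\log p)^{20}$, and apply Lemma~\ref{lem:tower} with $\nu=\lfloor\log H/(100\log p)\rfloor$. Then $m=[\Pi:U]\leq H^{1/50}$. Take $L=F$, $\alpha=t$, $\rho=0$, $b=14$ and $s\ll pH$. The group $W(U)$ has a quotient $W$ of order $n$ with $16s\leq n\leq16ps$. Theorem~\ref{thm:height}, applied to $Y_{U'}$, gives $H^2\ll m^6p^2H\log^2H$. This is false.
\end{proof}

It remains to prove Lemma~\ref{lem:tower}. Let $G$ be the image of $G_F$ in $\Aut(\Pi)$, and let $G_j$ be the subgroup acting trivially on $I/I^{j+1}$. Then $G=G_1$, and each $G_j/G_{j+1}$ is elementary abelian. An element $\sigma\in G_j$ satisfies $(\sigma-1)I^i\subseteq I^{i+j}$ for all $i$.

\begin{lem}\label{lem:galois}
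We have $\dim G_j/G_{j+1}\leq4^j$.
\end{lem}

\begin{proof}
By \cite[Sections 1, 2 and 4]{DeG}, the unipotent fundamental group of $\PP^1\setminus(-\mu_7)$ at $0$ is mixed Tate over $\OO[1/7]$. So $G_{K(\mu_{p^\infty})}$ acts on its $p$-adic realization through the unipotent radical of the motivic Galois group of $\OO[1/7]$. This radical is free on $\operatorname{rank}K_{2i-1}(\OO[1/7])=3$ generators in each weight $i\geq1$. There are $4^j-1$ non-empty words of weight at most $j$ in these generators.

Let $\tilde I$ be the augmentation ideal, over $\Z_p$, of the free pro-$p$ fundamental group of the same curve. The module $\tilde I/\tilde I^{j+2}$ is torsion free. By the above, $G_{K(\mu_{p^\infty})}$ acts on it through a compact subgroup of a unipotent group of dimension at most $4^j-1$. Also $G_F/G_{K(\mu_{p^\infty})}\simeq\Z_p$. Since $I/I^{j+2}$ is a quotient of $\tilde I/\tilde I^{j+2}$, the group $G/G_{j+1}$ has a subnormal series with at most $4^j$ cyclic factors. So does its subgroup $G_j/G_{j+1}$.
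\end{proof}

For a finite-dimensional space with a finite descending filtration $V=V_0\supseteq V_1\supseteq\cdots$, put
\[
\|V\|=\sum_j5^{-j}\dim V_j/V_{j+1}.
\]
This is additive for subspaces and quotients with their induced filtrations. If $V$ is spanned by vectors $v_i\in V_{w_i}$, then $\|V\|\leq\sum5^{-w_i}$.

We filter $V(U)$ and its quotients by the images of $U\cap\Pi_j$. We filter $M_U=\F_p[U\backslash\Pi]$ by the subspaces $M_UI^j$, and put $P(U)=\|M_U\|$. Choose a Jennings basis of $\Lambda$ (see \cite{Qu}) in which the factors coming from $U$ are written first. This shows that
\begin{equation}\label{eqn:jennings}
P(U)=\prod_{j\geq1}\bigl(1+5^{-j}+\dots+5^{-(p-1)j}\bigr)^{c_j},
\end{equation}
where $c_j=\dim\Pi_j/(U\cap\Pi_j)\Pi_{j+1}$.

\begin{lem}\label{lem:schreier}
If $U$ is admissible and $P(U)\geq p^3$, then $\|W(U)\|\geq P(U)/1000$.
\end{lem}

\begin{proof}
Write $V=V(U)$ and $P=P(U)$. We begin with a weighted Schreier inequality, as in \cite{EJ}. Shift the filtration of $M_U^6$ by one. The map
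\[
M_U^6\to M_UI,\qquad(a_i)\mapsto\sum a_i(g_i-1),
\]
is onto on each step of the filtration. So its kernel $Z$ has $\|Z\|=6P/5-(P-1)$.

The Fox derivatives of the seven relators of $\Pi$ lie in $I^{p-1}$. They define a map $M_U^7\to Z$ that raises the filtration by $p$ and has cokernel $H_1(U,\F_p)=V$. For $g\in U\cap\Pi_j$, the class of $g$ in this cokernel is represented by $(a_i)$, where $g-1=\sum a_i(g_i-1)$ with $a_i\in I^{j-1}$. Hence $\|Z\|\leq7\cdot5^{-p}P+\|V\|$, and $\|V\|\geq P/6$.

Next, lift bases of all the $G_j/G_{j+1}$ to elements $\sigma\in G$, and lift a filtered basis of $V_G$ to $V$, preserving weights. By Nakayama's lemma, $V$ is spanned by ordered monomials in the $\sigma-1$ applied to these vectors. So Lemma~\ref{lem:galois} gives
\[
\|V\|\leq\|V_G\|\prod_{j\geq1}(1-5^{-j})^{-4^j}\leq e^5\|V_G\|.
\]

Finally, $c$ induces a homomorphism $G_F\to V_G$ that is unramified outside $7p$. The class number of $F$ is at most $\exp(O(p\log p))$, so by Kummer theory the image has dimension $O(p)$. Thus $\|W(U)\|\geq P/(6e^5)-O(p)\geq P/1000$.
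\end{proof}

\begin{lem}\label{lem:start}
There is an admissible $U_0$ with $P(U_0)\geq p^3$ and $\log_p[\Pi:U_0]\leq6(\log p)^{18}$.
\end{lem}

\begin{proof}
Let $k=\lceil10\log\log p\rceil$, and let $U_0$ be generated by $\Pi_k$ and $c(G_F)$. It is admissible by the cocycle relation, and $\log_p[\Pi:U_0]\leq6^k\leq6(\log p)^{18}$. We show that $U_0/\Pi_k$ is small.

Let $G_K$ act on $\Lambda/I^k$ by $\sigma*\lambda=c(\sigma)\sigma(\lambda)$. Let $E$ be the image of $G_F$, a finite $p$-group. Let $E_j$ consist of the $\sigma\in E$ for which $\sigma-1$ raises the filtration by at least $j$. Choose generators of $E$ by lifting to $E_j$, for each $j$, a basis of the $j$-th graded piece of $E/E^p[E,E]$. We say that these have weight $j$.

Since $c(G_F)\subseteq\Pi_2$, the group $E/E_2$ is a quotient of $G/G_2$. So at most $4$ generators have weight $1$. The group $\Delta$ acts on $E_j/E_{j+1}$ by $\omega^j$. So for $2\leq j<k$ the number of generators of weight $j$ is at most $\dim H^1(\OO[1/7p],\F_p(j))$. The corresponding $H^2$ is a quotient of $K_{2j-2}(\OO[1/7])$ by \cite{DF}, and it vanishes by (G3). By Tate's Euler characteristic formula, $H^1$ has dimension $3$.

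Apply the non-empty words in the operators $\sigma-1$, for $\sigma$ a generator, to the element $1$. The resulting elements generate a subalgebra $\mathcal A$ of $\Lambda/I^k$ that contains $U_0/\Pi_k$. The first operator applied always takes $1$ into $I^2$. Hence the weights of these elements are counted by the series
\[
S(X)=\frac{4X^2+3X^2/(1-X)}{1-4X-3X^2/(1-X)}.
\]
It converges at $1/6$, with $S(1/6)=19/21$. So $S(1/\vartheta)<1$ for some absolute $\vartheta<6$, and
\[
\log_p\#(U_0/\Pi_k)\leq\dim\mathcal A\leq\frac{\vartheta^k}{1-S(1/\vartheta)}.
\]

As $k\leq p$, the space $\Pi_{k-1}/\Pi_k$ is the part of degree $k-1$ of the free Lie algebra on six generators. By Witt's formula, the exponent $c_{k-1}$ in \eqref{eqn:jennings} is therefore $\gg6^k/k$. Hence $\log P(U_0)\gg(6/5)^k/k\gg(\log p)^{3/2}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tower}]
Starting from $U_0$, we construct admissible subgroups $U_0\supset U_1\supset\cdots$, each of index $p$ in the previous one. Write $P_i=P(U_i)$ and $W_i=W(U_i)$. By \eqref{eqn:jennings} we have $P_i\geq p^3$, so $W_i\neq0$ by Lemma~\ref{lem:schreier}. Let $j$ be the lowest weight occurring in $W_i$. Let $U_{i+1}$ be the inverse image of a hyperplane of $W_i$ that contains the next step of the filtration. Then
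\[
P_{i+1}\geq(1+5^{-j})P_i,\qquad5^{-j}\dim W_i\geq\|W_i\|\geq P_i/1000.
\]
It follows that
\[
\frac1{P_i}-\frac1{P_{i+1}}\geq\frac{5^{-j}}{2P_i}\geq\frac1{2000\dim W_i}.
\]
Summing gives $\sum_i1/\dim W_i\leq2000/p^3<1/p$. So $\dim W_i\geq p\nu$ for some $i<\nu$, and we take $U=U_i$.
\end{proof}

\section{Proof of Theorem~\ref{thm:height}}\label{sec:height}

Write $N=mn$, $h=h(\alpha)$ and $\LL=\log(bN)$. On $Y\times Y$ let $\tau_1,\tau_2$ be the two pullbacks of $\tau$, and let $A_1,A_2$ be their polar divisors. The group $W$ acts diagonally. Because $W$ is abelian, it preserves each graph $\Gamma_\gamma=\{(\gamma y,y)\}$. For $O\subseteq W$ put $\Gamma_O=\sum_{\gamma\in O}\Gamma_\gamma$. The reduced divisor $\Xi=\{\tau_1=\tau_2\}$ contains $\Gamma_W$ and is linearly equivalent to $A_1+A_2$.

The point $(Q,R)$ will be close to the divisor
\[
D=\Xi-\Gamma_W+\Gamma_O
\]
for a set $O$ with at most $s$ elements. We shall see that invariant functions of small height that vanish along $D$ must also vanish to high order at $(Q,R)$. The next proposition implies that many functions vanishing along $D$ do not.

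\begin{prop}\label{prop:nef}
If $\#O\leq n/16$, then $(1-\frac1{2m})A_1+8b^2mA_2-D$ is nef.
\end{prop}

\subsection{A nef divisor}

For a divisor $C$ on the square of a curve of genus $g$, let $d_1,d_2$ be its degrees over the two factors. By the Hodge index theorem, the quadratic form $2d_1d_2-C^2$ is positive semi-definite. If $C$ is reduced and contains no fibre, then adjunction and the Riemann--Hurwitz formula give $C^2\geq-(2g-2)d_2$. For $Y$ we have $2g-2\leq(b-2)N$.

\begin{lem}\label{lem:upper}
If $\#O\leq n/16$, then every effective divisor $C$ on $Y\times Y$ satisfies
\[
C\cdot\Gamma_O\leq\tfrac14nd_1+4b^2mNd_2.
\]
\end{lem}

\begin{proof}
This is clear for fibres. For $C=\Gamma_\gamma$ the left side is at most $bN$, since $\Gamma_\gamma\cdot\Xi=2N$ and $\Gamma_\gamma^2=2-2g$. Both sides are linear and $W$-invariant. So we may assume that $C$ is the reduced $W$-orbit of some other irreducible curve. Let $O'$ be the set of $\gamma\in O$ with $C\cdot\Gamma_\gamma\geq n$.

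Put $k=\#O'$ and $e=C\cdot\Gamma_{O'}$, so that $e\geq kn$. We have $2k^2-\Gamma_{O'}^2\leq kbN$. The Cauchy--Schwarz inequality gives
\begin{align*}
e&\leq k(d_1+d_2)+\sqrt{(2d_1+bN)d_2\,kbN}\\
&\leq k(d_1+d_2)+\Bigl(kd_1+\frac{bNd_2}2\Bigr)+\Bigl(\frac{kn}2+\frac{b^2N^2d_2}{2n}\Bigr).
\end{align*}
As $kn\leq e$, we obtain $e\leq4kd_1+3b^2mNd_2$.

It remains to show that $C\cdot\Gamma_{O\setminus O'}\leq bNd_2$. Let $\gamma\in O\setminus O'$, and let $c$ be a point of the normalization of $C$ above a point $(\gamma y,y)$. The stabilizer $W_c\subseteq W_y$ is non-trivial, as otherwise the orbit of $c$ would contribute at least $n$ to $C\cdot\Gamma_\gamma$. In particular $\tau(y)\in B$.

Choose a local parameter $\varpi$ at $y$ on which $W_y$ acts by a character. Put $\varpi_1=\varpi(\gamma^{-1}y_1)$ and $\varpi_2=\varpi(y_2)$, so that $\varpi_1-\varpi_2$ is a local equation of $\Gamma_\gamma$. The function $\varpi_1/\varpi_2-1$ is $W_c$-invariant. If it vanished at $c$, it would do so to order at least $\#W_c$, and the orbit of $c$ would again contribute at least $n$. So $c$ contributes at most $\ord_c\varpi_2$ to $C\cdot\Gamma_\gamma$.

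Exactly $\#W_y$ graphs pass through $(\gamma y,y)$. The numbers $\ord_c\varpi_2$, for all $c$ with second coordinate $y$, add up to $d_2$. Hence
\[
C\cdot\Gamma_{O\setminus O'}\leq d_2\sum_{\tau(y)\in B}\#W_y\leq bNd_2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nef}]
The genus $g'$ of $Z=Y/W$ satisfies $2g'\leq bm$. Consider an irreducible curve on $Z\times Z$ with degrees $d_1',d_2'$. By Cauchy--Schwarz, its intersection number with the diagonal is at least
\[
d_1'-\sqrt{(2d_1'+2g')d_2'\cdot2g'}\geq\tfrac34d_1'-6g'd_2'.
\]
(This is also true for fibres.) The pullback of this diagonal is $\Gamma_W$. By the projection formula, $C\cdot\Gamma_W\geq\frac34nd_1-3bNd_2$ for every effective $C$ on $Y\times Y$. With Lemma~\ref{lem:upper} this gives
\[
C\cdot D\leq\Bigl(1-\frac1{2m}\Bigr)Nd_1+8b^2mNd_2.
\]
Since $C\cdot A_i=Nd_i$, the proposition follows.
\end{proof}

\subsection{Local discs}

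Absolute values extend the usual ones on $\Q$, and sums over places carry the weights $[L_v:\Q_v]/[L:\Q]$. For $a\notin B\cup\{\infty\}$ put
\[
r_v(a)=\kappa_v\min(1,\dist_v(a,B)),\qquad\eta(a)=-\sum_v\log r_v(a),
\]
where $\kappa_v=|N|_v^2$ for finite $v$ and $\kappa_v=(bN)^{-2}$ for infinite $v$.

\begin{lem}\label{lem:discs}
The cover $\tau$ splits into analytic sections over the disc $|T-a|_v<r_v(a)$ in $\C_v$. We have $\eta(\alpha)\ll b(h+1)+\LL$. If $a=\rho$, or if $a$ is a root of unity outside $\mu_b$, then $\eta(a)\ll\LL$.
\end{lem}

\begin{proof}
For infinite $v$ the cover splits over any disc that avoids $B$. Let $v$ be finite. Geometrically $\tau$ is a tower of $\log_pN$ covers, each given by a $p$-th root of a function $f$. Consider a section of one stage over an open disc with centre $a$ and radius $r$ that avoids $B$. On it, $f$ is the $p$-th power of a rational function times a unit $1+\phi$ with $\phi(a)=0$. Then $|\phi(T)|_v\leq|T-a|_v/r$. So the binomial series for $(1+\phi)^{1/p}$ converges on the disc of radius $|p|_v^2r$. The first assertion follows by induction.

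Next, $\eta(\alpha)\leq4\LL+\sum_{\beta\in B}h(\alpha-\beta)$. The distance from $\rho$ to $B$ is at least $|b|_v$ at finite places and at least $1/b$ at infinite ones. For a root of unity $a\notin\mu_b$, the corresponding lower bounds are $|a^b-1|_v$ and $|a^b-1|_v/(2b)$, and we apply the product formula.
\end{proof}

Call $v$ \emph{close} if $|\alpha-\rho|_v<r_v(\rho)$. Then
\begin{equation}\label{eqn:gain}
\sum_{v\text{ close}}\log\frac{r_v(\rho)}{|\alpha-\rho|_v}\geq h(\alpha-\rho)-\eta(\rho)\geq h-O(\LL).
\end{equation}
For a close place $v$, take the sections through $Q$ and through $R$ over the disc around $\rho$. Together they parametrize a branch of $\Xi$. This branch lies either on $\Xi-\Gamma_W$ or on a single graph $\Gamma_{\gamma_v}$. The element $\gamma_v$ depends only on the place $v$ of $L$, because $Q$, $R$ and the graphs are defined over $L$.

Let $O$ be the set of all the $\gamma_v$. Then $\#O\leq s\leq n/16$, and at every close place the branch lies on $D$. Having fixed $O$, we may enlarge $L$ so that it contains $\mu_n$.

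\subsection{The auxiliary functions}

Let $d$ be a multiple of $8m$ that is large in terms of all the data. Put
\[
e_1=\Bigl(1-\frac1{4m}\Bigr)d,\qquad e_2=9b^2md,\qquad V=H^0(e_1A_1+e_2A_2-dD)^W.
\]
We regard the elements $f\in V$ as rational functions, and expand them at $(Q,R)$ as
\[
f=\sum c_{ij}(f)(\tau_1-\alpha)^i(\tau_2-\rho)^j.
\]

\begin{lem}\label{lem:jets}
The linear forms $c_{ij}$ with $i\leq d/(8m)$ and $j\leq dN$ are independent on $V$.
\end{lem}

\begin{proof}
By Proposition~\ref{prop:nef}, the divisor $E=(e_1-d/(8m))A_1+e_2A_2-dD$ is $d$ times a fixed ample $\Q$-divisor. By Serre vanishing, every section of $E$ on $\tau^{-1}(\alpha)\times Y$ extends to $Y\times Y$. The group $W$ acts freely on $\tau^{-1}(\alpha)$. So, by averaging, every section on $\{Q\}\times Y$ extends to an invariant section.

On this curve $E$ has degree at least $8b^2mdN$. Hence for each $j\leq dN$ there is an invariant section $f_j$ whose restriction has order exactly $j$ at $R$. The functions $(\tau_1-\alpha)^if_j$ with $i\leq d/(8m)$ lie in $V$. On them the forms $c_{ij}$ give a triangular matrix with non-zero diagonal.
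\end{proof}

To define heights on $V$, split each $W$-eigenspace of $\tau_*\OO_Y$ into line bundles. This gives eigenfunctions $u_1,\dots,u_N$ and integers $m_k$ such that, for every $e$, the functions $\tau^iu_k$ with $0\leq i\leq e-m_k$ form a basis of $H^0(Y,e\tau^*\infty)$. The characteristic polynomials of the $u_k$ show that
\[
|u_k|_v\leq C_v\max(1,|\tau|_v)^{m_k},
\]
with $C_v\geq1$ independent of $d$ and equal to $1$ for almost all $v$. The invariant products of two such functions form a basis of $H^0(e_1A_1+e_2A_2)^W$. Each of them is bounded by
\begin{equation}\label{eqn:sup}
C_v^2\max(1,|\tau_1|_v)^{e_1}\max(1,|\tau_2|_v)^{e_2}.
\end{equation}
Let $h(f)$ be the projective height of the coordinates of $f$ in this basis. The constants $C_v$ and the size of the basis contribute $o(d)$ to the height estimates below.

\begin{lem}\label{lem:siegel}
Let $s'=N-n+\#O$. Then $V$ has a basis whose heights have sum $O(b^2m^2s'\LL d^3)+o(d^3)$.
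\end{lem}

\begin{proof}
Let $\partial=\partial/\partial\tau_1$. An invariant section $f$ of $e_1A_1+e_2A_2$ lies in $V$ if and only if $\partial^if$ vanishes on $D$ for all $i<d$. On each component of $D$, the function $(\tau_1^b-1)^i\partial^if$ has poles only above $\infty$, of order less than $11b^2md$. So it is enough to impose the vanishing at the points of $D$ above $11b^2md$ distinct roots of unity outside $\mu_b$. Above each of them $D$ has $Ns'$ points, in $ms'$ orbits.

Thus $V$ is cut out by $O(b^2m^2s'd^2)$ linear forms, each a value of $\partial^if/i!$. By \eqref{eqn:sup}, Lemma~\ref{lem:discs} and Cauchy's inequality, each form has height $O(d\LL)$. So the subspace $V$ has height $O(b^2m^2s'\LL d^3)$. By Siegel's lemma in the form of \cite{BV}, it has a basis whose heights have sum at most this plus $O_L(\dim V)=o(d^3)$.
\end{proof}

\begin{lem}\label{lem:liouville}
Let $f\in V$, and let $(i,j)$ be minimal for the componentwise order among the pairs with $c_{ij}(f)\neq0$. Then
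\[
\frac{dh}{4m}\leq h(f)+i\eta(\alpha)+j\eta(\rho)+O(d\LL).
\]
\end{lem}

\begin{proof}
Let $|f|_v$ be the largest absolute value of a coordinate of $f$. By \eqref{eqn:sup} and Cauchy's inequality,
\[
|c_{ij}(f)|_v\leq C_v'|f|_v\max(1,|\alpha|_v)^{e_1}r_v(\alpha)^{-i}r_v(\rho)^{-j}.
\]
Here $C_v'=C_v^2$ for finite $v$. For infinite $v$ we have $C_v'=e^{O(d)}$, because $e_2\kappa_v\leq9d$.

Let $v$ be close, and put $r=r_v(\rho)$. On the product of the sections through $Q$ and $R$ we have $f=(\tau_1-\tau_2)^dg$ with $g$ analytic. The minimality of $(i,j)$ gives $c_{ij}(f)=(\alpha-\rho)^dc_{ij}(g)$. The function $g$ satisfies the same bound as $f$, multiplied by $r^{-d}$. For finite $v$ this follows from the multiplicativity of the Gauss norm. For infinite $v$ it follows from the maximum principle on $|\tau_1-\rho|\leq4r$, $|\tau_2-\rho|\leq r$. So at a close place the estimate improves by the factor $(|\alpha-\rho|_v/r)^d$. The lemma now follows from the product formula and \eqref{eqn:gain}.
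\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:height}]
Let $\epsilon>0$ be a small absolute constant. We may assume $h\geq m\LL/\epsilon$, since otherwise the theorem is clear. By Lemmas~\ref{lem:discs} and~\ref{lem:liouville}, every $f\in V$ with $h(f)\leq\epsilon dh/m$ has $c_{ij}(f)=0$ for
\[
i\leq i_0=\frac{\epsilon d}{bm},\qquad j\leq j_0=d\min\Bigl(N,\frac{\epsilon h}{m\LL}\Bigr).
\]
By Lemma~\ref{lem:jets}, every basis of $V$ therefore has at least $i_0j_0$ members of height greater than $\epsilon dh/m$. Compare this with Lemma~\ref{lem:siegel} and let $d\to\infty$. We get
\[
h\min\Bigl(N,\frac h{m\LL}\Bigr)\ll b^3m^4s'\LL.
\]
Now $s'\leq N$ and $s'\leq s+(m-1)n$. So either $h\ll b^3m^4\LL$ or $h^2\ll b^3m^5(s+(m-1)n)\LL^2$. Each of these implies the theorem.
\end{proof}

\section{The remaining exponents}

We have not solved \eqref{eqn:main} for all large $p$. The condition $p\equiv2\pmod3$ is used only to remove the unit $\varepsilon$, and the condition $p\not\equiv1\pmod7$ only in Lemma~\ref{lem:local}. Nor does the argument settle the signature $(5,5,p)$, also studied in \cite{DS}. There the analogue of the cover \eqref{eqn:kummer} has degree $p^4$ and reaches only heights of size $p^3$. This falls short of the range in which the second descent applies.

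\begin{thebibliography}{99}

\bibitem{AH} L. M. Adleman and D. R. Heath-Brown, \emph{The first case of Fermat's last theorem}, Invent. Math. 79 (1985).

\bibitem{BEH} E. Bayer-Fluckiger, V. Emery and J. Houriet, \emph{Hermitian lattices and bounds in $K$-theory of algebraic integers}, arXiv:1406.5953.

\bibitem{Be} S. Beckmann, \emph{On extensions of number fields obtained by specializing branched coverings}, J. Reine Angew. Math. 419 (1991).

\bibitem{BCDF1} N. Billerey, I. Chen, L. Dieulefait and N. Freitas, \emph{On Darmon's program for the generalized Fermat equation, I}, arXiv:2205.15861.

\bibitem{BCDF2} N. Billerey, I. Chen, L. Dieulefait and N. Freitas, \emph{On Darmon's program for the generalized Fermat equation, II}, arXiv:2308.07062.

\bibitem{Bo1} E. Bombieri, \emph{On Weil's ``th\'eor\`eme de d\'ecomposition''}, Amer. J. Math. 105 (1983).

\bibitem{Bo2} E. Bombieri, \emph{Effective Diophantine approximation on $\mathbb G_m$}, Ann. Scuola Norm. Sup. Pisa 20 (1993).

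\bibitem{BV} E. Bombieri and J. Vaaler, \emph{On Siegel's lemma}, Invent. Math. 73 (1983).

\bibitem{DS} S. R. Dahmen and S. Siksek, \emph{Perfect powers expressible as sums of two fifth or seventh powers}, Acta Arith. 164 (2014).

\bibitem{Da} H. Darmon, \emph{Rigid local systems, Hilbert modular forms, and Fermat's last theorem}, Duke Math. J. 102 (2000).

\bibitem{DG} H. Darmon and A. Granville, \emph{On the equations $z^m=F(x,y)$ and $Ax^p+By^q=Cz^r$}, Bull. London Math. Soc. 27 (1995).

\bibitem{DM} H. Darmon and L. Merel, \emph{Winding quotients and some variants of Fermat's last theorem}, J. Reine Angew. Math. 490 (1997).

\bibitem{DeG} P. Deligne and A. B. Goncharov, \emph{Groupes fondamentaux motiviques de Tate mixte}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005).

\bibitem{DF} W. G. Dwyer and E. M. Friedlander, \emph{Algebraic and etale $K$-theory}, Trans. Amer. Math. Soc. 292 (1985).

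\bibitem{EJ} M. Ershov and A. Jaikin-Zapirain, \emph{Groups of positive weighted deficiency and their applications}, J. Reine Angew. Math. 677 (2013).

\bibitem{Fr} N. Freitas, \emph{On Fermat-type equations of signature $(r,r,p)$}, arXiv:2609.32509.

\bibitem{KP} T. Keller and C. Pagano, \emph{Golod--Shafarevich for arithmetic surfaces}, arXiv:2610.06461.

\bibitem{Ki} M. Kim, \emph{The motivic fundamental group of $\PP^1\setminus\{0,1,\infty\}$ and the theorem of Siegel}, Invent. Math. 161 (2005).

\bibitem{Kr} A. Kraus, \emph{Sur l'\'equation $a^3+b^3=c^p$}, Experiment. Math. 7 (1998).

\bibitem{Qu} D. Quillen, \emph{On the associated graded ring of a group ring}, J. Algebra 10 (1968).

\bibitem{So} C. Soul\'e, \emph{A bound for the torsion in the $K$-theory of algebraic integers}, Doc. Math., Extra Vol. Kato (2003).

\bibitem{TP} \emph{Two-point Chowla and multiplicative functions at shifted primes}, preprint, arXiv:2612.15815.

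\bibitem{Vo} P. Vojta, \emph{Siegel's theorem in the compact case}, Ann. of Math. 133 (1991).

\bibitem{Wa} L. C. Washington, \emph{Introduction to Cyclotomic Fields}, 2nd ed., Springer, 1997.

\end{thebibliography}

\end{document}
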